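\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\uw}{\underline{w}}
\newcommand{\uh}{\underline{h}}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title[The Morse index of the electroweak sphaleron]{Morse index and non-degeneracy\\ of the electroweak sphaleron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the second variation of the energy at the sphaleron, the saddle point of the Weinberg--Salam theory, at zero mixing angle. For every positive Higgs mass we prove that all unstable modes are spherically symmetric and that all non-spherical zero modes are generated by symmetries. If the Higgs and $W$ masses satisfy $m_H^2\le\frac92m_W^2$, as their measured values do, we prove that the sphaleron has Morse index exactly one and is non-degenerate. Some restriction on the masses is necessary, since the index tends to infinity with $m_H/m_W$.
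\end{abstract}

\maketitle

\section{Introduction}

We consider the $SU(2)$ Yang--Mills--Higgs energy with a Higgs doublet,
\begin{equation}\label{eq:energy}
E(A,\Phi)=\int_{\R^3}\Big(\frac12\sum_{i<j}|F_{ij}|^2+2\sum_i|D_i\Phi|^2+\frac\kappa2\big(1-|\Phi|^2\big)^2\Big)dx .
\end{equation}
Here $\Phi$ takes values in the quaternions $\HH$, the one-form $A$ takes values in $\im\HH=\R^3$, and
$$
F_{ij}=\partial_iA_j-\partial_jA_i+A_i\times A_j,\qquad D_i\Phi=\partial_i\Phi+\tfrac12A_i\Phi .
$$
This is the static bosonic energy of the Weinberg--Salam theory at zero mixing angle. Its only parameter is the squared mass ratio $\kappa=m_H^2/m_W^2>0$. The measured masses $m_H\approx125$ GeV and $m_W\approx80.4$ GeV give $\kappa\approx2.4$.

Let $r=|x|$ and $n=x/r$. In \cite{DHN}, Dashen, Hasslacher and Neveu looked for critical points of the form
\begin{equation}\label{eq:ansatz}
A=-(1+w(r))\,n\times dn,\qquad \Phi=h(r)\,n .
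\end{equation}
For such fields the energy equals
\begin{equation}\label{eq:reduced}
4\pi\int_0^\infty\Big(w'^2+\frac{(1-w^2)^2}{2r^2}+h^2(1-w)^2+2r^2h'^2+\frac\kappa2r^2(1-h^2)^2\Big)dr ,
\end{equation}
and the Euler--Lagrange equations of \eqref{eq:energy} become
\begin{align}
\label{eq:w} w''+r^{-2}w(1-w^2)+h^2(1-w)&=0,\\
\label{eq:h} (r^2h')'-\tfrac12(1-w)^2h+\tfrac\kappa2r^2h(1-h^2)&=0 .
\end{align}
We call a solution $(w,h)$ a \emph{profile} if $-1<w<1$ and $0<h<1$ in $(0,\infty)$, if $w,h\to1$ at infinity, and if $(1+w)/r^2$ and $h/r$ extend to smooth even functions. By the maximum principle, $1-w$, $1-h$ and their derivatives then decay exponentially. For every $\kappa>0$ a profile is obtained by minimizing \eqref{eq:reduced} with these boundary values; see Burzlaff \cite{Bu}. We shall see that there is no other one. The corresponding pair \eqref{eq:ansatz} is the \emph{sphaleron}.

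Manton \cite{Ma} and Klinkhamer and Manton \cite{KlMa} interpreted this solution as the top of the energy barrier between topologically distinct vacua. Thermal transitions over this barrier are the source of baryon number violation in the early universe within the Standard Model \cite{KRS,ArMc}; see \cite{Wu} for a recent account.

\medskip

From now on $(A,\Phi)$ denotes the sphaleron. For a perturbation $u=(a,\phi)$ in $H^1=H^1(\R^3;\R^{9}\times\HH)$ we set
$$
Q(u):=\frac12\frac{d^2}{d\tau^2}\Big|_{\tau=0}E(A+\tau a,\Phi+\tau\phi).
$$
This is a bounded quadratic form on $H^1$. Its \emph{Morse index} is the maximal dimension of a subspace on which it is negative definite. Its null space consists of the $H^1$ solutions of the linearized field equations.

The symmetries of $E$ produce such solutions. The gauge transformations $(A,\Phi)\mapsto(UA\bar U-2\,dU\,\bar U,U\Phi)$ with $|U|=1$ give
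$$
\Gamma\xi:=\big(D\xi,-\tfrac12\xi\Phi\big),\qquad D\xi:=d\xi+A\times\xi,\qquad \xi\in H^2=H^2(\R^3;\R^3).
$$
Translations and right multiplications of $\Phi$ by unit quaternions give, after a gauge correction, the six exponentially decaying solutions
\begin{equation}\label{eq:modes}
u_i:=\Big(\sum_jF_{ij}\,dx_j,\ D_i\Phi\Big),\qquad
u_{3+i}:=\Big(D(\Phi e_i\bar\Phi),\ \tfrac12(1-|\Phi|^2)\Phi e_i\Big),
\end{equation}
where $e_1,e_2,e_3$ is the standard basis of $\im\HH$. Spatial rotations give nothing new. We put
$$
\mathcal Z:=\Gamma H^2+\spa\{u_1,\dots,u_6\}
$$
and say that the sphaleron is \emph{non-degenerate} if the null space of $Q$ equals $\mathcal Z$.

The semiclassical formula for the transition rate \cite{ArMc,CLMW} presupposes that the sphaleron has exactly one unstable direction and is non-degenerate. That it has at least one has been known since 1984 \cite{Bu,FoHo}. The remaining assertions have rested on numerical computations. Kunz and Brihaye \cite{KuBr} and Yaffe \cite{Ya} found a single spherically symmetric unstable mode for $m_H$ up to about $12m_W$, and further ones beyond this value. Non-spherical perturbations were studied numerically by Baacke and Lange \cite{BaLa} and in computations of the fluctuation determinant such as \cite{CLMW}. To our knowledge, neither index one nor non-degeneracy has been proved for any value of $\kappa$.

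We prove both in a range of $\kappa$ containing the physical value. For all $\kappa$ we reduce the question to the space $\mathcal O\subset H^1$ of spherically symmetric perturbations of odd parity, that is, those of the form
$$
a=a_1(r)\,dn+a_2(r)\,n\,dr,\qquad \phi=\phi_0(r),\qquad a_1,a_2,\phi_0\ \text{real}.
$$
This space and its orthogonal complement are also orthogonal with respect to $Q$.

\begin{theorem}\label{thm:nonrad}
Let $\kappa>0$. If $u\in H^1$ is orthogonal to $\mathcal O$, then $Q(u)\ge0$, with equality if and only if $u\in\mathcal Z$.
\end{theorem}

\begin{theorem}\label{thm:main}
If $0<\kappa\le\frac92$, then the sphaleron has Morse index one and is non-degenerate. As $\kappa\to\infty$, its Morse index tends to infinity.
\end{theorem}

The number $\frac92$ corresponds to $m_H\approx170$ GeV. It is well below the numerical threshold $\kappa\approx144$, which our argument does not reach. We do not treat a non-zero mixing angle, for which the sphaleron is not spherically symmetric.

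Our strategy is the one used by Frank, Kim and Pistoia \cite{FKP} for the critical Lane--Emden system, which in turn builds on \cite{LuWe}. One decomposes according to angular momentum $\ell$, treats $\ell=0$ and $\ell=1$ with the functions generated by dilations and translations, and excludes $\ell\ge2$ by an identity comparing these channels with $\ell=1$. Gustafson and Sigal \cite{GuSi} followed a related scheme for abelian vortices.

In our problem a channel contains up to five coupled functions. The couplings change sign with $w$, so the sign arguments for cooperative systems are not available. We therefore replace the Wronskian identities of \cite{FKP} by identities for quadratic forms. By using a symmetry mode and the pure gauge modes together, we write every channel other than $\mathcal O$ as an explicit sum of squares. The proofs use no numerical computation and need only the following facts about the profile.

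\begin{lemma}\label{lem:profile}
For every $\kappa>0$ the profile is unique, and
\begin{equation}\label{eq:mono}
h'>0\qquad\text{and}\qquad 0<rw'<2(1+w)\qquad\text{in }(0,\infty).
\end{equation}
If $\kappa\le\frac92$, then moreover $h'(0)>0$ and
\begin{equation}\label{eq:Lambda}
\frac\kappa2r^2(1-h^2)\le\frac{25(1+w)}{10+4(1+w)}\qquad\text{in }(0,\infty).
\end{equation}
\end{lemma}

In the physics literature one works with the fluctuation operator in the background gauge. Equip $L^2$ with the squared norm $\int(|a|^2+4|\phi|^2)\,dx$, and let $\mathcal L$ be the self-adjoint operator with quadratic form $2Q(u)+\|\Gamma^*u\|_{2}^2$ on $H^1$. Theorem~\ref{thm:main} then has the following spectral consequence.

\begin{corollary}\label{cor:main}
If $0<\kappa\le\frac92$, then $\mathcal L$ has exactly one negative eigenvalue, which is simple, and a kernel of dimension six. The rest of its spectrum is positive and bounded away from zero.
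\end{corollary}

Theorem \ref{thm:nonrad} is proved in Section \ref{sec:nonrad}, Theorem \ref{thm:main} and its corollary in Section \ref{sec:rad}, and Lemma \ref{lem:profile} in Section \ref{sec:profile}.

%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm:nonrad}}\label{sec:nonrad}

Throughout the paper we use the positive functions
$$
f:=1-w,\qquad g:=1+w,\qquad B:=fg,\qquad K:=r^2h^2,\qquad v:=rw' .
$$
Equation \eqref{eq:w} reads $r^2w''=-wB-Kf$.

\subsection{The unitary gauge}

On $\R^3\setminus\{0\}$ the gauge transformation $U=\bar n$ takes the sphaleron to
\begin{equation}\label{eq:unitary}
A=(w-1)\,n\times dn,\qquad\Phi=h .
\end{equation}
We express $u=(a,\phi)$ in this gauge and define, on $\R^3\setminus\{0\}$,
$$
\hat u=(\hat a,\chi):=u+\Gamma\big(2h^{-1}\im\phi\big).
$$
Then $\chi=\re\phi$ is real. Let $\mathcal D$ be the space of smooth perturbations with compact support in $\R^3\setminus\{0\}$. It is dense in $H^1$, and $Q(u)=Q(\hat u)$ for $u\in\mathcal D$.

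\begin{lemma}\label{lem:gauge}
A perturbation $u\in H^1$ satisfies $\hat u=0$ if and only if $u\in\Gamma H^2$. Moreover, $\hat u_1,\dots,\hat u_6$ are linearly independent.
\end{lemma}

\begin{proof}
Clearly $\widehat{\Gamma\xi}=0$. Conversely, let $\hat u=0$. In the original gauge, $u=\Gamma\xi$ on $\R^3\setminus\{0\}$ for some $\xi\in H^1_{\rm loc}(\R^3\setminus\{0\})$. Thus $D\xi=a\in H^1$ and $h\xi\in L^2$. Since $|\nabla|\xi||\le|a|\in L^6$, Morrey's inequality on dyadic annuli shows that $\xi$ is bounded near the origin. Hence $\xi$ and $d\xi=a-A\times\xi$ belong to $L^2$. A point is removable for $H^1$, so $\xi\in H^1(\R^3)$, and the same equation gives $\xi\in H^2$.

In the gauge \eqref{eq:unitary} we have $\hat u_i=(\partial_iA,h'n_i)$ and $\hat u_{3+i}=(A\times e_i,0)$ for $i=1,2,3$. These are linearly independent.
\end{proof}

\subsection{Angular momentum decomposition}

On $\Sph^2$ let $\nabla$ be the Levi-Civita connection, let $JV=n\times V$, and let $V_1$, $V_2=JV_1$ be a local orthonormal frame. We regard $\hat a$ as a one-form on $(0,\infty)\times\Sph^2$ and write
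$$
\hat a(\partial_r)=b\,n+JZ,\qquad \hat a(V)=\langle W,V\rangle n+JSV\quad\text{for }V\in T\Sph^2 .
$$
Here $b$ is a function, $Z$ and $W$ are tangent vector fields, and $S$ is an endomorphism of $T\Sph^2$, all depending on $r$. For the connection \eqref{eq:unitary},
$$
D_Vn=wV,\quad D_VZ=\nabla_VZ-w\langle V,Z\rangle n,\quad F(\partial_r,V)=w'JV,\quad F(V_1,V_2)=-Bn .
$$
Consequently the linearized curvature is
\begin{align*}
(d_A\hat a)(\partial_r,V)&=\langle W'-\nabla b+wJZ,V\rangle n+J(S'-\nabla Z+wbJ)V,\\
(d_A\hat a)(V_1,V_2)&=(\curl W+w\tr S)\,n+J(d^\nabla S-wW),
\end{align*}
where $d^\nabla S=(\nabla_{V_1}S)V_2-(\nabla_{V_2}S)V_1$. The quadratic part of the curvature contributes through
\begin{align*}
\sum_i\big\langle F(\partial_r,V_i),\hat a(\partial_r)\times\hat a(V_i)\big\rangle&=w'\big(\langle JW,Z\rangle-b\langle J,S\rangle\big),\\
\big\langle F(V_1,V_2),\hat a(V_1)\times\hat a(V_2)\big\rangle&=-B\det S .
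\end{align*}
Finally, $2|D\Phi|^2=2|d\Phi|^2+\frac12\Phi^2|A|^2$ whenever $\Phi$ is real. Thus, for $u\in\mathcal D$,
\begin{align}
Q(u)=\int_0^\infty\!\!\int_{\Sph^2}\Big\{&\tfrac12|W'-\nabla b+wJZ|^2+\tfrac12|S'-\nabla Z+wbJ|^2\notag\\
&+w'\big(\langle JW,Z\rangle-b\langle J,S\rangle\big)\notag\\
&+\frac{(\curl W+w\tr S)^2+|d^\nabla S-wW|^2-2B\det S}{2r^2}\label{eq:Q}\\
&+\tfrac12h^2(|W|^2+|S|^2)+\tfrac12K(b^2+|Z|^2)-2hf\chi\tr S\notag\\
&+2r^2\chi'^2+2|\nabla\chi|^2+\big(f^2+\kappa r^2(3h^2-1)\big)\chi^2\Big\}\,d\omega\,dr .\notag
\end{align}

Let $y$ run through a real orthonormal basis of spherical harmonics. If $y$ has degree $\ell$, put
$$
\mu:=\tfrac12\ell(\ell+1),\qquad k:=\mu-1,\qquad m:=\sqrt\mu,\qquad T:=\nabla^2y+\mu yI .
$$
The tensor $T$ is symmetric and traceless, and
\begin{gather*}
\int_{\Sph^2}|\nabla y|^2=2\mu,\qquad\int_{\Sph^2}|T|^2=2\mu k,\qquad\curl J\nabla y=-2\mu y,\\
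d^\nabla(yI)=J\nabla y,\qquad d^\nabla T=kJ\nabla y .
\end{gather*}
By the completeness of scalar, vector and tensor harmonics, $\hat u$ is a sum over $y$ of \emph{even} and \emph{odd} partial waves, which are given respectively by
\begin{align*}
(S,W,Z,b,\chi)&=\big(syI+tT,\ \alpha J\nabla y,\ z\nabla y,\ 0,\ \eta y\big),\\
(S,W,Z,b,\chi)&=\big(J(syI+tT),\ -\alpha\nabla y,\ zJ\nabla y,\ \beta y,\ 0\big).
\end{align*}
The coefficients $s,t,\alpha,z,\beta,\eta$ are functions of $r$. The coefficient $t$ is absent for $\ell\le1$, and $\alpha$ and $z$ are absent for $\ell=0$. Different waves do not interact in \eqref{eq:Q}. An odd wave contributes
\begin{align}
q_\ell^-(s,t,\alpha,z,\beta):=\int_0^\infty\Big\{&(s'+\mu z+w\beta)^2+\mu(\alpha'+wz+\beta)^2-2w'(\mu\alpha z+\beta s)\notag\\
&+\mu k(t'-z)^2+\frac{\mu(s+kt-w\alpha)^2-B(s^2-\mu kt^2)}{r^2}\label{eq:qminus}\\
&+h^2(s^2+\mu\alpha^2+\mu kt^2)+K\big(\mu z^2+\tfrac12\beta^2\big)\Big\}dr,\notag
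\end{align}
and an even wave contributes
\begin{align}
q_\ell^+(s,t,\alpha,z,\eta):={}&q_\ell^-(s,t,\alpha,z,0)+\int_0^\infty\Big\{\frac{2(ws-\mu\alpha)^2}{r^2}-4hf\eta s\notag\\
&\qquad+2r^2\eta'^2+\big(4\mu+f^2+\kappa r^2(3h^2-1)\big)\eta^2\Big\}dr .\label{eq:qplus}
\end{align}

By a \emph{density} we mean a quadratic form in $s,t,\alpha,\eta$, their first derivatives, and $z,\beta$, whose coefficients are continuous functions of $r\in(0,\infty)$. The theorem will follow from the next result.

\begin{proposition}\label{mainprop}
For $(\ell,\pm)\ne(0,-)$ there is a pointwise non-negative density $p_\ell^\pm$ such that $q_\ell^\pm=\int_0^\infty p_\ell^\pm\,dr$ on $C_c^\infty(0,\infty)$. Let $s,t,\alpha,\eta\in H^1_{\rm loc}(0,\infty)$ and $z,\beta\in L^2_{\rm loc}(0,\infty)$ be the coefficients of a wave with $p^\pm_\ell=0$ almost everywhere.
\begin{enumerate}
\item[(a)] If the wave is odd and $\ell=1$, then $(s,\alpha,z,\beta)$ is a multiple of $(f,-f,0,0)$. If it is odd and $\ell\ge2$, then it vanishes.
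\item[(b)] If the wave is even and $\ell=0$, then it vanishes.
\item[(c)] If the wave is even and $\ell=1$, then $(s,\alpha,z,\eta)$ is a multiple of
\begin{equation}\label{eq:transl}
(s_0,\alpha_0,z_0,h'):=\Big(w'+\frac fr,\ -\frac fr,\ \frac f{r^2},\ h'\Big).
\end{equation}
\item[(d)] If the wave is even and $\ell\ge2$, then it vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:nonrad}]
The energy and the sphaleron are invariant under rotations, acting simultaneously on $\R^3$ and by conjugation on $\HH$. They are also invariant under the parity $(A,\Phi)\mapsto(\iota^*A,-\iota^*\Phi)$, where $\iota(x)=-x$. The orthogonal projection $\Pi$ onto $\mathcal O$ is obtained by averaging over rotations and taking the odd part. Therefore $\Pi\mathcal D\subset\mathcal D$,
\begin{equation}\label{eq:split}
Q(u)=Q(\Pi u)+Q(u-\Pi u),
\end{equation}
and $\widehat{\Pi u}$ is the odd wave of $\hat u$ with $\ell=0$.

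The coefficients of each wave of $\hat u$ depend continuously on $u\in H^1$, with $z,\beta$ in $L^2_{\rm loc}(0,\infty)$ and $s,t,\alpha,\eta$ in $H^1_{\rm loc}(0,\infty)$. Indeed, the tangential part of $\hat a$ contains only angular derivatives of $\phi$, and these can be moved onto the harmonics.

Let $\Pi u=0$ and approximate $u$ by elements of $\mathcal D\cap\ker\Pi$. The proposition gives $Q(u)\ge\int_Ip_\ell^\pm\,dr\ge0$ for every wave of $\hat u$ and every compact $I\subset(0,\infty)$. If $Q(u)=0$, it follows that $\hat u$ lies in the six-dimensional space described in (a) and (c).

This applies in particular to $u_1,\dots,u_6$, which transform as vectors under rotations and hence lie in $\ker\Pi$. By Lemma \ref{lem:gauge} the $\hat u_i$ span that space, and by the same lemma $u\in\mathcal Z$. Conversely, $Q$ vanishes on $\mathcal Z$.
\end{proof}

In the remainder of this section all integrals are over $(0,\infty)$, and all identities are stated for functions in $C^\infty_c(0,\infty)$.

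\subsection{The odd waves}

\begin{proof}[Proof of Proposition \ref{mainprop}. Part (a)]
Since $\ell\ge1$, we have $m\ge1$. Put
$$
\sigma_\pm:=s\pm m\alpha,\qquad z_\pm:=mz\pm\beta,\qquad w_\pm:=m\pm w>0 .
$$
The first line of the integrand in \eqref{eq:qminus} equals
$$
\frac12\sum_\pm\Big((\sigma_\pm'+w_\pm z_\pm)^2-2w_\pm'\sigma_\pm z_\pm\Big).
$$
Up to a total derivative, this is
$$
\frac12\sum_\pm\Big(\Sigma_\pm^2-\frac{w_\pm''}{w_\pm}\sigma_\pm^2\Big),\qquad
\Sigma_\pm:=w_\pm\big((\sigma_\pm/w_\pm)'+z_\pm\big).
$$
By \eqref{eq:w}, $-w_\pm''=\pm(r^{-2}wB+h^2f)$. We collect the terms containing $h^2$ by means of
$$
s^2+\mu\alpha^2=\tfrac12(\sigma_+^2+\sigma_-^2),\qquad 1\pm\frac f{w_\pm}=\frac{m\pm1}{w_\pm}.
$$
For the terms containing $r^{-2}$ we note that $w_+w_-=k+B$. With $\zeta:=s-w\alpha$,
\begin{gather*}
\frac w2\Big(\frac{\sigma_+^2}{w_+}-\frac{\sigma_-^2}{w_-}\Big)-s^2=-\frac{\mu\zeta^2}{k+B},\\
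(\zeta+kt)^2+kBt^2-\frac{B\zeta^2}{k+B}=\frac{k\,(\zeta+(k+B)t)^2}{k+B}.
\end{gather*}
Hence we may take
\begin{align*}
p_\ell^-={}&\frac12\sum_\pm\Big(\Sigma_\pm^2+\frac{m\pm1}{w_\pm}h^2\sigma_\pm^2\Big)+K\big(\mu z^2+\tfrac12\beta^2\big)\\
&+\mu k\Big((t'-z)^2+h^2t^2+\frac{(\zeta+(k+B)t)^2}{r^2(k+B)}\Big).
\end{align*}
If $\ell\ge2$, then $m>1$ and $k>0$, so $p_\ell^-=0$ forces all coefficients to vanish. If $\ell=1$, it forces $z=\beta=\sigma_+=0$ and $(\sigma_-/f)'=0$.
\end{proof}

\subsection{The even waves with $\ell=0$ and $\ell=1$}

We shall use Picone's identity: for smooth positive $\varrho$ and $\varphi$,
\begin{equation}\label{eq:picone}
\int\varrho\,\eta'^2\,dr=\int\Big(\varrho\varphi^2\big((\eta/\varphi)'\big)^2-\frac{(\varrho\varphi')'}{\varphi}\eta^2\Big)dr .
\end{equation}

\begin{proof}[Proof of Proposition \ref{mainprop}. Part (b)]
The pair $(w(\tau r),\tau h(\tau r))$ solves \eqref{eq:w} and \eqref{eq:h} with $1-h^2$ replaced by $\tau^2-h^2$. Its derivative at $\tau=1$ is $(v,\eta_*)$, where $\eta_*:=(rh)'>0$. Hence
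\begin{align}
\label{eq:v}-v''+\big(r^{-2}(3w^2-1)+h^2\big)v&=2hf\eta_*,\\
-2(r^2\eta_*')'+\big(f^2+\kappa r^2(3h^2-1)\big)\eta_*&=2hfv+2\kappa r^2h .\notag
\end{align}
By \eqref{eq:picone} we may take
$$
p_0^+=v^2\big((s/v)'\big)^2+2r^2\eta_*^2\big((\eta/\eta_*)'\big)^2+2hfv\eta_*\Big(\frac sv-\frac\eta{\eta_*}\Big)^2+\frac{2\kappa r^2h}{\eta_*}\eta^2 .
$$
This vanishes only if $\eta=s=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}. Part (c)]
Put
$$
P:=\frac vf,\qquad\nu:=-\frac{\alpha_0}{s_0}=\frac{rz_0}{s_0}=\frac1{1+P}.
$$
We have
\begin{equation}\label{eq:P}
rP'=P+P^2-wg-K\qquad\text{and}\qquad\frac{w+\nu}\nu=g+wP>0 .
\end{equation}
The first relation follows from \eqref{eq:w}. The inequality is clear where $w\ge0$. Where $w<0$, \eqref{eq:mono} gives $f(g+wP)=B+wv>g(f+2w)=g^2$.

\medskip

\emph{Step 1. The Higgs field.} Differentiation of \eqref{eq:h}, after division by $r^2$, gives
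$$
-2(r^2h'')'+\big(4+f^2+\kappa r^2(3h^2-1)\big)h'=2hfs_0 .
$$
Therefore, by \eqref{eq:picone} with $\varphi=h'$,
\begin{equation}\label{eq:step1}
q_1^+=G(s,\alpha,z)+\int\Big\{2r^2h'^2\big((\eta/h')'\big)^2+2hh'fs_0\Big(\frac\eta{h'}-\frac s{s_0}\Big)^2\Big\}dr,
\end{equation}
where
\begin{align}
G(s,\alpha,z):=\int\Big\{&(s'+z)^2+(\alpha'+wz)^2-2w'\alpha z+Kz^2+h^2(s^2+\alpha^2)\notag\\
&+\frac{3w^2s^2-6ws\alpha+(2+w^2)\alpha^2}{r^2}-2rhh'\nu s^2\Big\}dr .\label{eq:G}
\end{align}

\emph{Step 2. The translation mode.} Let
$$
X_0:=s_0'+z_0=w''-\frac{w'}r,\qquad Y_0:=\alpha_0'+wz_0=\frac{w'}r+\frac B{r^2}.
$$
From \eqref{eq:w} and its derivative we obtain
\begin{align}
X_0'&=3r^{-2}(w^2s_0-w\alpha_0)+h^2s_0-2hh'f,\notag\\
Y_0'&=-w'z_0+r^{-2}\big((2+w^2)\alpha_0-3ws_0\big)+h^2\alpha_0,\notag\\
0&=X_0+wY_0-w'\alpha_0+Kz_0 .\label{eq:gauss}
\end{align}
These equations say that $\mathbf x_0:=(s_0,\alpha_0,z_0)$ satisfies $G(\mathbf x_0,\cdot)=0$ on test functions, where $G(\cdot,\cdot)$ is the associated bilinear form.

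Write $(s,\alpha,z)=c\,\mathbf x_0+\tilde{\mathbf x}$ with $c:=s/s_0$ and $\tilde{\mathbf x}=(0,\tilde\alpha,\tilde z)$, and set
$$
X:=s_0c'+\tilde z=s'+z-cX_0,\qquad Y:=\alpha_0c'+\tilde\alpha'+w\tilde z=\alpha'+wz-cY_0 .
$$
Subtracting $0=G(\mathbf x_0,c^2\mathbf x_0+2c\tilde{\mathbf x})$ from $G(c\,\mathbf x_0+\tilde{\mathbf x})$, we find
$$
G=\int\Big\{X^2+Y^2+K\tilde z^2-2w'\tilde\alpha\tilde z-2Y_0c'\tilde\alpha+\Big(\frac{2+w^2}{r^2}+h^2\Big)\tilde\alpha^2\Big\}dr .
$$
With $\lambda:=Y_0/s_0$ we have
$$
Y_0c'=\lambda(X-\tilde z),\qquad\tilde\alpha'=Y+\nu X-(w+\nu)\tilde z .
$$
We add $(\psi\tilde\alpha^2)'$ to the integrand, where $\psi:=(\lambda-w')/(w+\nu)$ is smooth by \eqref{eq:P}. This choice removes the product $\tilde\alpha\tilde z$. Completing the squares, we arrive at
\begin{equation}\label{eq:Gsquares}
G=\int\Big\{\big(X-(\lambda-\nu\psi)\tilde\alpha\big)^2+(Y+\psi\tilde\alpha)^2+K\tilde z^2+\mathcal R\,\tilde\alpha^2\Big\}dr
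\end{equation}
with a smooth function $\mathcal R$ that depends only on the profile.

\medskip

\emph{Step 3. The sign of $\mathcal R$.} We determine $\mathcal R$ by inserting $(s,\alpha,z)=(\theta,w\theta,-\theta')$ with arbitrary $\theta\in C_c^\infty(0,\infty)$. This is a gauge variation of $A$ alone. From \eqref{eq:G}, an integration by parts and \eqref{eq:w},
$$
G=\int\big\{K\theta'^2+(h^2g-2rhh'\nu)\theta^2\big\}dr .
$$
On the other hand,
$$
\tilde\alpha=(w+\nu)\theta,\qquad\tilde z=-\theta'-\frac\nu r\theta,\qquad X=-\frac{X_0}{s_0}\theta,\qquad Y=(w'-\lambda)\theta .
$$
Thus $Y+\psi\tilde\alpha=0$, and by \eqref{eq:gauss},
$$
X-(\lambda-\nu\psi)\tilde\alpha=-\frac{X_0+wY_0-w'\alpha_0}{s_0}\,\theta=rh^2\nu\,\theta .
$$
So \eqref{eq:Gsquares} gives
$$
G=\int\Big\{K\theta'^2+\Big((1+K)h^2\nu^2-(rh^2\nu)'+(w+\nu)^2\mathcal R\Big)\theta^2\Big\}dr .
$$
Comparing the two expressions and using \eqref{eq:P}, we conclude that
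\begin{align*}
(w+\nu)^2\mathcal R&=h^2\big(g+\nu+r\nu'-(1+K)\nu^2\big)\\
&=h^2\nu^2\big(g^2+gP+P(g+wP)\big)>0 .
\end{align*}

We let $p_1^+$ be the sum of the integrands in \eqref{eq:step1} and \eqref{eq:Gsquares}. If it vanishes, then $\tilde\alpha=\tilde z=X=0$. Hence $c$ is constant, and $\eta=ch'$ by \eqref{eq:step1}.
\end{proof}

\subsection{Comparison of the higher even waves with $\ell=1$}

\begin{proof}[Proof of Proposition \ref{mainprop}. Part (d)]
Let $\ell\ge2$. It is convenient to denote the first coefficient of the wave by $\mu s$ instead of $s$. Put $\gamma:=ws-\alpha$ and $\delta:=s+t$. We claim that
\begin{align}
q_\ell^+(\mu s,t,\alpha,z,\eta)={}&\mu\,q_1^+(s,\alpha,z,\eta/m)+\mu k\int\big\{(s'+z)^2+(t'-z)^2+h^2t^2\big\}dr\notag\\
&+\mu k\int\frac{2\gamma^2+2w\gamma\delta+(k+B)\delta^2}{r^2}\,dr\label{eq:compare}\\
&+k\int\Big\{(mhs)^2-\frac{4f}{m+1}(mhs)\,\eta+4\eta^2\Big\}dr .\notag
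\end{align}
Indeed, let $\zeta=s-w\alpha$. In the difference of the two forms, the coefficient of $r^{-2}$ is
$$
2\mu k\gamma^2+\mu(\zeta+k\delta)^2-\mu\zeta^2+\mu kB\,\delta(\delta-2s).
$$
Since $\zeta-Bs=w\gamma$, this gives the second line of \eqref{eq:compare}. The other terms are read off directly from \eqref{eq:qminus} and \eqref{eq:qplus}, using $\mu-m=km/(m+1)$.

The integrand in the second line is positive definite in $(\gamma,\delta)$, because $|w|<1$ and $k\ge2$. The one in the third line is positive definite in $(s,\eta)$, because $f<2<m+1$. Together with part (c), the identity \eqref{eq:compare} therefore defines a non-negative density. If this density vanishes, then $s=\eta=t=\gamma=0$, and hence also $\alpha=z=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:rad}

It remains to study
$$
q_0^-(s,\beta)=\int_0^\infty\Big\{(s'+w\beta)^2-2w'\beta s+\frac{K-B}{r^2}s^2+\frac12K\beta^2\Big\}dr .
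$$
We denote the unique zero of $w$ by $r_0$.

\subsection{Unstable directions}\label{subsec:neg}

Let $\theta$ be smooth on $[0,r_0]$, zero near $0$ and constant near $r_0$. Take $(s,\beta)=(w\theta,-\theta')$ on $(0,r_0)$ and $(s,\beta)=0$ elsewhere. This defines a Lipschitz perturbation with compact support in $\R^3\setminus\{0\}$. An integration by parts, together with \eqref{eq:w} and $w(r_0)=0$, gives
\begin{equation}\label{eq:neg}
q_0^-=\int_0^{r_0}h^2\big(\tfrac12r^2\theta'^2+w\theta^2\big)dr .
\end{equation}
Let $\theta$ rise from $0$ to $1$ on $(\delta,2\delta)$ and equal $1$ afterwards. As $\delta\to0$, \eqref{eq:neg} tends to $\int_0^{r_0}h^2w\,dr<0$. We thus recover the known fact that, for every $\kappa>0$, there is a $u_-\in\mathcal O$ with $Q(u_-)<0$.

Now let $\kappa\to\infty$. By uniqueness, the profile minimizes \eqref{eq:reduced}. The trial functions $\min\{2r-1,1\}$ and $\min\{\sqrt\kappa\,r,1\}$ show that its energy stays bounded. Hence $g\le C\sqrt r$, so that $w\le-\frac12$ on an interval $(0,\delta_0)$ independent of $\kappa$. Moreover $h\to1$ locally uniformly in $(0,\infty)$, since $h$ is increasing and $\int r^2(1-h^2)^2dr\to0$.

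The sharp constant in Hardy's inequality is $\frac14<1$. Therefore $\int(r^2\theta'^2-\theta^2)\,dr$ is negative definite on subspaces of $C_c^\infty(0,\delta_0)$ of arbitrarily large finite dimension. On each of them \eqref{eq:neg} is negative definite for large $\kappa$. This proves the second assertion of Theorem \ref{thm:main}.

\subsection{A differential inequality}

Let $\epsilon:=rh'/h>0$ and $\Lambda:=\frac\kappa2r^2(1-h^2)$, and let a dot denote $r\frac d{dr}$. Equations \eqref{eq:w} and \eqref{eq:h} imply
\begin{equation}\label{eq:system}
\begin{gathered}
\dot w=v,\qquad\dot v=v-wB-Kf,\qquad\dot K=2(1+\epsilon)K,\\
\dot\epsilon=\tfrac12f^2-\epsilon-\epsilon^2-\Lambda .
\end{gathered}
\end{equation}
The restriction on $\kappa$ enters the argument only through the following lemma.

\begin{lemma}\label{lem:Theta}
If $\kappa\le\frac92$, then $\Theta:=4(\epsilon+w)v^2+K(4v+K-B)>0$ in $(0,\infty)$.
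\end{lemma}

\begin{proof}
\emph{Step 1.} Let $M:=v+K-B$. We show that $M>g^2/3$ in $(0,r_0]$ and $M>0$ in $(r_0,\infty)$. By \eqref{eq:system},
$$
\dot M=(2g-1)M+gB+(2\epsilon-w)K .
$$
In $(0,r_0]$ we have $w\le0$, $g\le1$ and $v<2g$. Hence $M_1:=M-g^2/3$ satisfies
$$
\dot M_1-(2g-1)M_1>g^2\Big(\frac{2g-1}3+2-g-\frac43\Big)=\frac{g^2(1-g)}3\ge0 .
$$
Thus $r\exp\big(-\int_0^r2g(\rho)\rho^{-1}d\rho\big)M_1$ is strictly increasing in $(0,r_0]$. It vanishes at the origin, so $M_1>0$ there. At a first zero of $M$ in $(r_0,\infty)$ we would have $K<B$ and therefore $\dot M\ge gB-wK>0$, which is impossible.

\medskip

\emph{Step 2.} We show that $M_2:=\epsilon+w+K/3>0$ in $(0,r_0]$. By \eqref{eq:system} and Step 1,
\begin{align*}
\dot M_2+(1+\epsilon-w)M_2&=\tfrac12B+v-\Lambda+K\big(1+\epsilon-\tfrac w3\big)\\
&\ge\tfrac32B+M-\Lambda>g\big(3-\tfrac76g\big)-\Lambda .
\end{align*}
For $0\le g\le1$ we have $(10+4g)(3-\frac76g)=30+\frac13g-\frac{14}3g^2>25$. By \eqref{eq:Lambda}, the right side is therefore positive. Since $1+\epsilon-w\ge1$, the integrating factor tends to zero at the origin, where $M_2$ is bounded because $h'(0)>0$. Hence $M_2>0$.

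\medskip

\emph{Step 3.} We have $\Theta=4(\epsilon+w)v^2+K(3v+M)$. Where $w\ge0$, this is positive by Step 1. Where $w<0$, we have $v<2$, and the two steps give $\Theta>Kv(3-\frac43v)>0$.
\end{proof}

\subsection{Positivity on a hyperplane}

Let $\kappa\le\frac92$. We complete the squares in $q_0^-$ with a function that has exactly one pole. A related transformation was used in \cite{VBLS} to count the odd spherical instabilities of Einstein--Yang--Mills solitons, where there is no Higgs field. Put
$$
N:=K+2wv,\qquad\psi:=-\frac{2v^2}{rN},\qquad\text{so that}\qquad w'+w\psi=\frac{Kw'}N .
$$

\begin{lemma}\label{lem:hyper}
The function $N$ has exactly one zero $r_1\in(0,\infty)$. If $s,\beta\in C_c^\infty(0,\infty)$ and $s(r_1)=0$, then
\begin{equation}\label{eq:q0}
q_0^-(s,\beta)=\int_0^\infty\Big\{(s'+w\beta+\psi s)^2+\frac K2\Big(\beta-\frac{2w's}N\Big)^2+\frac{h^2\Theta}{N^2}s^2\Big\}dr .
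\end{equation}
\end{lemma}

\begin{proof}
We first verify the identity
\begin{equation}\label{eq:ident}
-4v\dot vN+2v^2\dot N+2v^2N-4v^4-2v^2K+(K-B)N^2=K\Theta .
\end{equation}
Write $\dot v=v-C$ with $C:=K-w(K-B)$. Then
$$
\dot N=2(1+\epsilon)K+2v^2+2w(v-C),
$$
and the left side of \eqref{eq:ident} reduces to
$$
4\epsilon Kv^2+4vC(K+wv)+(K-B)N^2 .
$$
Since $N^2=K^2+4wv(K+wv)$, this equals $4\epsilon Kv^2+4vK(K+wv)+(K-B)K^2$, which is $K\Theta$.

At a zero of $N$, \eqref{eq:ident} and Lemma \ref{lem:Theta} give $\dot N>2v^2+K>0$. So $N$ has at most one zero, and it is simple. By \eqref{eq:mono}, $g/r^2$ is decreasing, so $v/r^2$ has a positive limit at the origin, while $K=O(r^4)$. Hence $N<0$ near the origin. Since $N(r_0)>0$, the zero exists.

If $s(r_1)=0$, then $\psi s^2$ is smooth with compact support. We add its derivative to the integrand of $q_0^-$ and complete the squares. This produces the first two terms in \eqref{eq:q0}, together with $s^2$ times
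$$
\psi'-\psi^2-\frac{2Kw'^2}{N^2}+\frac{K-B}{r^2}.
$$
The last expression is the left side of \eqref{eq:ident} divided by $r^2N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the first assertion remains to be shown. For $u\in H^1$ let $L(u)$ be the value at $r_1$ of the coefficient $s$ of the odd wave of $\hat u$ with $\ell=0$. The functional $L$ is continuous and $L(u)=L(\Pi u)$. Since $\mathcal D\cap\mathcal O$ is dense in $\mathcal O$, the space $\mathcal D\cap\mathcal O\cap\ker L$ is dense in $\mathcal O\cap\ker L$.

Let $u\in\mathcal O\cap\ker L$. By approximation, $Q(u)$ is at least the integral in \eqref{eq:q0} taken over any compact subset of $(0,\infty)\setminus\{r_1\}$. By Lemma \ref{lem:Theta}, $Q(u)\ge0$, and equality implies $\hat u=0$, that is, $u\in\Gamma H^2$. Combining this with \eqref{eq:split} and Theorem \ref{thm:nonrad}, we obtain
\begin{equation}\label{eq:final}
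Q\ge0\quad\text{on }\ker L,\qquad\text{with equality only on }\mathcal Z .
\end{equation}
Thus the Morse index is at most one. By Subsection \ref{subsec:neg} it equals one, and $L(u_-)\ne0$.

Now let $u$ belong to the null space of $Q$, and choose $c\in\R$ with $L(u+cu_-)=0$. Then $0\le Q(u+cu_-)=c^2Q(u_-)$, so $c=0$. By \eqref{eq:final}, $u\in\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We have $\Gamma^*u=-\sum_iD_ia_i-2\im(\phi\bar\Phi)$. After an integration by parts, the form of $\mathcal L$ becomes
$$
\int_{\R^3}\Big(\sum_{i,j}|D_ia_j|^2+4|D\phi|^2+h^2|a|^2+4|\im(\phi\bar\Phi)|^2+4\kappa\big(\re(\phi\bar\Phi)\big)^2\Big)dx
$$
plus terms of order zero with coefficients linear in $F$, $D\Phi$ and $1-h^2$. These coefficients vanish at infinity, so the essential spectrum of $\mathcal L$ lies in $[\min\{1,\kappa\},\infty)$.

Similarly, $\Gamma^*\Gamma=-\sum_iD_i^2+h^2$ has essential spectrum in $[1,\infty)$. It is injective, so it is an isomorphism from $H^2$ to $L^2$. Hence every $u\in H^1$ is uniquely of the form $u=\tilde u+\Gamma\xi$ with $\Gamma^*\tilde u=0$ and $\xi\in H^2$. The form of $\mathcal L$ at $u$ equals $2Q(\tilde u)+\|\Gamma^*\Gamma\xi\|_2^2$. Thus $\mathcal L$ has the same index as $Q$, and its kernel is isomorphic to $\mathcal Z/\Gamma H^2$. By Lemma \ref{lem:gauge} this quotient has dimension six.
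\end{proof}

%%%%%%%%%%%%%%%%%%

\section{Proof of Lemma \ref{lem:profile}}\label{sec:profile}

\subsection{A comparison principle}

Let $(w,h)$ be any profile. Since $-wf<2$, equation \eqref{eq:w} gives
$$
(r^2g'-2rg)'=-wfg-Kf-2g<0 .
$$
Therefore
\begin{equation}\label{eq:g}
rw'<2g,\qquad\text{and $g/r^2$ is decreasing.}
\end{equation}

We call $(\uw,\uh)\in C^2[0,\infty)^2$ a \emph{subsolution} if $-1<\uw<1$ and $0<\uh<1$ in $(0,\infty)$, if $1+\uw=O(r^2)$ at the origin and $\uw\to1$ at infinity, and if the left sides of \eqref{eq:w} and \eqref{eq:h} are non-negative at $(\uw,\uh)$. The next lemma is proved by the sliding method \cite{BeNi}, with dilations in place of translations.

\begin{lemma}\label{lem:comp}
If $(\uw,\uh)$ is a subsolution, then $w(\tau r)\ge\uw(r)$ and $h(\tau r)\ge\uh(r)$ for all $r>0$ and $\tau\ge1$.
\end{lemma}

\begin{proof}
Write $w_\tau(r)=w(\tau r)$ and $h_\tau(r)=h(\tau r)$. Let $\mathcal T$ be the closed set of all $\tau\ge1$ with $w_\tau\ge\uw$.

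\medskip

\emph{Step 1. If $\tau\in\mathcal T$, then $h_\tau\ge\uh$.} Otherwise let $(\rho_1,\rho_2)$ be a component of $\{\uh>h_\tau\}$. The Wronskian $I:=r^2(\uh'h_\tau-\uh h_\tau')$ satisfies $I(\rho_1)\ge0$. In $(\rho_1,\rho_2)$,
$$
I'\ge\tfrac12\uh h_\tau\Big((1-\uw)^2-(1-w_\tau)^2+\kappa r^2\big(\tau^2(1-h_\tau^2)-(1-\uh^2)\big)\Big)>0 .
$$
So $\uh/h_\tau$ is larger than one and increasing there. But its limit at $\rho_2\le\infty$ is at most one, a contradiction.

\medskip

\emph{Step 2. Large $r$.} The difference $d:=w_\tau-\uw$ satisfies
\begin{equation}\label{eq:d}
d''\le\Big(\frac{w_\tau^2+w_\tau\uw+\uw^2-1}{r^2}+\uh^2\Big)d-(\tau^2h_\tau^2-\uh^2)(1-w_\tau).
\end{equation}
Fix $R$ such that $w,\uw\ge\frac35$ on $[R,\infty)$. On this interval the coefficient of $d$ in \eqref{eq:d} is positive for all $\tau\ge1$, and $d\to0$ at infinity. By the maximum principle, $\tau\in\mathcal T$ provided that
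\begin{equation}\label{eq:suff}
w_\tau\ge\uw\ \text{ on }[0,R]\qquad\text{and}\qquad\tau h_\tau\ge\uh\ \text{ on }[R,\infty).
\end{equation}

\emph{Step 3. Sliding.} We first check \eqref{eq:suff} for large $\tau$. The second condition is clear. For the first, choose $R_1$ with $w\ge\max_{[0,R]}\uw$ on $[R_1,\infty)$. This settles the points with $\tau r\ge R_1$. If $\tau r\le R_1$, then \eqref{eq:g} gives $g(\tau r)\ge\tau^2r^2g(R_1)/R_1^2\ge1+\uw(r)$ for large $\tau$.

Now let $\tau\in\mathcal T$ with $\tau>1$. By Step 1 and \eqref{eq:d}, $d''<(2r^{-2}+1)d$. Since $d\ge0$, it follows that $d>0$ in $(0,\infty)$. The function $r^2e^r$ satisfies the opposite differential inequality, so $d\ge\delta r^2$ on $[0,R]$ for some $\delta>0$.

Since $|\partial_\tau w_\tau|\le Cr^2$ on $[0,R]$, the first condition in \eqref{eq:suff} holds for all $\tau'$ near $\tau$. So does the second, because $\tau>1$, $h_\tau\ge\uh$, and $h_{\tau'}/h_\tau\to1$ uniformly on $[R,\infty)$ as $\tau'\to\tau$. Thus $\mathcal T\cap(1,\infty)$ is non-empty, open and closed in $(1,\infty)$. Hence $\mathcal T=[1,\infty)$, and Step 1 completes the proof.
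\end{proof}

\subsection{Uniqueness, monotonicity and an explicit subsolution}

\begin{proof}[Proof of Lemma \ref{lem:profile}]
Every profile is a subsolution. Lemma \ref{lem:comp} with $\tau=1$ therefore gives uniqueness. Applied with $(\uw,\uh)=(w,h)$ and $\tau>1$, it gives $w'\ge0$ and $h'\ge0$.

At a zero of $v=rw'$, equation \eqref{eq:v}, whose derivation used only \eqref{eq:w}, would give $v''<0$. This contradicts $v\ge0$. At a zero of $h'$ we would have $h''=0$ and, by \eqref{eq:h}, $h'''=\frac12h\,(f^2/r^2)'<0$. This contradicts $h'\ge0$. Together with \eqref{eq:g}, this proves \eqref{eq:mono}.

Let now $\kappa\le\frac92$ and put
$$
\rho^2:=\frac{10}\kappa\ge\frac{20}9,\qquad\sigma:=\frac{9r^2}{5\rho^2},\qquad
\uw:=\frac{r^2-\rho^2}{r^2+\rho^2},\qquad\uh:=\Big(\frac\sigma{1+\sigma}\Big)^{1/2}.
$$
We claim that $(\uw,\uh)$ is a subsolution. Since $r\uw'=1-\uw^2$, the left side of \eqref{eq:w} equals
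$$
(1-\uw)\Big(\uh^2-\frac{4r^2}{(r^2+\rho^2)^2}\Big).
$$
It is non-negative because
$$
(r^2+\rho^2)^2-4\big(r^2+\tfrac59\rho^2\big)=r^4+(2\rho^2-4)r^2+\rho^2\big(\rho^2-\tfrac{20}9\big)\ge0 .
$$
Next,
$$
\frac{(r^2\uh')'}{\uh}=\frac{2-\sigma}{(1+\sigma)^2},\qquad
\frac{(1-\uw)^2}2=\frac2{(1+\frac59\sigma)^2},\qquad
\frac\kappa2r^2(1-\uh^2)=\frac{25}9\,\frac\sigma{1+\sigma}.
$$
So the left side of \eqref{eq:h}, multiplied by $(1+\sigma)^2/\uh$, equals
$$
2+\frac{16}9\sigma+\frac{25}9\sigma^2-2\Big(\frac{1+\sigma}{1+\frac59\sigma}\Big)^2 .
$$
This is non-negative since $1+\sigma\le(1+\frac49\sigma)(1+\frac59\sigma)$, and the claim follows.

By Lemma \ref{lem:comp}, $h\ge\uh$ and $w\ge\uw$. The first inequality gives $h'(0)>0$. The second is equivalent to $\sigma\le9g/(5f)$. Consequently
$$
\frac\kappa2r^2(1-h^2)\le\frac{25}9\,\frac\sigma{1+\sigma}\le\frac{25g}{5f+9g}=\frac{25g}{10+4g},
$$
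which is \eqref{eq:Lambda}.
\end{proof}

\end{document}
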